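\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N_0}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Intermittency in the Kraichnan shell model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the nearest neighbour shell model of a passive scalar advected by a white-in-time velocity. For every shell spacing and every roughness exponent we prove that the even stationary structure functions obey power laws whose exponents do not depend on the forcing, and that dimensional scaling fails at every positive order other than two.

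We also determine the growth of the exponents. If $\lambda$ is the shell spacing and $\xi$ the roughness exponent, then
\[
\log\zeta_{2p}=\sqrt{\tfrac12(2-\xi)\log\lambda\,\log p}+O(\log\log p).
\]
The exponents are therefore unbounded, but grow more slowly than any power of the order. The main tool is a dual inclusion process which is absorbed at infinity.
\end{abstract}

\section{Introduction}

A turbulent field is called intermittent when the scaling exponents of its structure functions are not proportional to their order. The standard test case is Kraichnan's model \cite{K68}, a passive scalar advected by a Gaussian velocity with no memory in time. Kraichnan predicted anomalous exponents for it \cite{K94}, and perturbation theory traced them to zero modes of the equations for the correlation functions \cite{CFKL,GK}. See \cite{FGV} for a review.

The shell version of the model keeps one variable for each scale. It was introduced by Wirth and Biferale \cite{WB} and, in the nearest neighbour form studied here, by Benzi, Biferale and Wirth \cite{BBW}, who computed the fourth order exponent from a scaling ansatz. Its anomalous exponents have been studied by perturbation theory \cite{AM}, and their behaviour at high order by instanton calculations \cite{BDDL}. Thalabard and Mailybaev \cite{TM} relate the zero modes of such a model to a hidden scaling symmetry. These works combine formal arguments with numerics.

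On the rigorous side, Barbato, Flandoli and Morandin \cite{BFM} proved anomalous dissipation for a stochastic dyadic model, by reducing it to the real form of the present linear model and representing second moments with a birth and death chain. Mailybaev \cite{M} constructed a nonlinear shell model designed so that its anomalous exponents can be computed. For the Kraichnan shell model itself we know of no proof that the exponents exist or that they are anomalous, nor of a determination of their growth.

In this paper we settle these three questions, with no small parameter. The even structure functions are comparable to powers of the wave number, with exponents $\zeta_{2p}$ that are independent of the forcing (Theorem \ref{scaling}). Dimensional scaling fails by a power at every real order $q>0$, $q\ne2$ (Theorem \ref{anomaly}). Finally, $\zeta_{2p}$ is determined up to powers of $\log p$ (Theorem \ref{growth}). Its growth differs both from the square root law of Kraichnan's closure \cite{K94} and from the saturation seen in simulations of the continuum model \cite{CLMV}. We make no claim here about the continuum model.

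The starting point is that the shell energies form a Brownian energy process with geometrically increasing conductances. The duality between this process and the symmetric inclusion process is due to Giardin\`a, Kurchan, Redig and Vafayi \cite{GKR,GKRV}. The use of absorbed dual particles to compute stationary moments goes back to \cite{KMP}, and is developed for these processes in \cite{CGGR}. The estimates that we apply to the dual adapt classical devices: fractional moments, Agmon's weighted identity \cite{A} and Moser's estimate for the logarithm of a supersolution \cite{Mo}.

\section{Model definition}

Fix a shell spacing $\lambda>1$ and a roughness exponent $\xi\in[0,2)$, and set
\[
k_n=\lambda^n,\qquad \mu=\lambda^{2-\xi}>1,\qquad c_n=\mu^n\qquad(n\in\Z).
\]
The shell variables are either real or complex. We put $\alpha=1/2$ in the real case and $\alpha=1$ in the complex case. Constants $c,C\in(0,\infty)$ may depend on the parameters of the model and may change from line to line. They never depend on the shell index, nor on the cutoffs $N$ and $\kappa$ introduced below.

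\subsection{Shell variables}

Let $B_n,W_n$ be independent real, respectively complex, Brownian motions, normalized so that $\E|B_n(t)|^2=\E|W_n(t)|^2=t$. Let $a_n=\sqrt{\alpha c_n}$ for $n\ge0$ and $a_{-1}=0$. The forcing is given by numbers $\sigma_n\ge0$, not all zero, which vanish for $n>n_0$. For a diffusivity $\kappa\ge0$ and a Galerkin cutoff $N\ge n_0$, the model is the It\^o system
\begin{equation}\label{model}
d\theta_n=a_{n-1}\theta_{n-1}\,dB_{n-1}-a_n\theta_{n+1}\,d\overline B_n
-\Big(\frac{a_{n-1}^2+a_n^2}{2}+\kappa k_n^2\Big)\theta_n\,dt+\sqrt{\alpha\sigma_n}\,dW_n,
\end{equation}
for $0\le n\le N$, with $\theta_{N+1}=0$ and $\theta(0)=0$. The structure functions are
\begin{equation}\label{Sq}
S_q(n)=\lim_{N\to\infty,\ \kappa\to0}\ \lim_{t\to\infty}\E|\theta_n(t)|^q,\qquad q>0 .
\end{equation}
We show in Proposition \ref{moments} that the limits exist, and that those in $N$ and $\kappa$ may be taken in any order.

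\begin{remark}
The term $(a_{n-1}^2+a_n^2)/2$ is the Stratonovich correction, so that advection conserves $\sum|\theta_n|^2$ except at the last shell. In the complex case, conjugating every other shell and rotating the noises gives the model of \cite{BBW}. The factor $\alpha$ in $a_n^2$ only fixes the unit of time.
\end{remark}

\subsection{Energy variables}

By It\^o's formula the energies $z_n=|\theta_n|^2$ form a diffusion with generator
\begin{equation}\label{gen}
\sum_{n=0}^{N-1}\cA_n-\alpha c_Nz_N\partial_N-2\kappa\sum_nk_n^2z_n\partial_n+\sum_n\sigma_n(z_n\partial_n^2+\alpha\partial_n).
\end{equation}
Here $\partial_n=\partial/\partial z_n$ and, with $\nabla_n=\partial_n-\partial_{n+1}$,
\[
\cA_n=c_n\big[z_nz_{n+1}\nabla_n^2-\alpha(z_n-z_{n+1})\nabla_n\big]
\]
is the generator of the Brownian energy process on the edge $(n,n+1)$. We call this edge $n$.

\begin{prop}\label{dose}
Let $y(t)$ be the energies of the unforced system, started with unit energy in shell $n$ and none elsewhere. Set $Q_n(t)=\int_0^t\sum_x\sigma_xy_x(s)\,ds$. In the forced system, $z_n(t)$ has the law of $Q_n(t)$ times an independent Gamma variable of shape $\alpha$ and scale $1$.
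\end{prop}

\begin{proof}
Let $U(s,t)$ be the propagator of the unforced linear system. Given $B$, the variable $\theta_n(t)$ is a centered Gaussian, circular in the complex case, of variance
\[
\alpha\int_0^t\sum_x\sigma_x|U(t-s,t)_{nx}|^2\,ds .
\]
In Stratonovich form, the noise matrix of the system is anti-Hermitian and the drift is real and diagonal. Hence $s\mapsto U(t-s,t)^*$ solves the same equation as $s\mapsto U(0,s)$, driven by the Brownian motions $B_x(t-s)-B_x(t)$. The variance therefore has the law of $\alpha Q_n(t)$.
\end{proof}

\section{Duality}

\subsection{Dual process}

A dual configuration $\eta=(\eta_x)$ consists of $p=|\eta|$ particles on $\N$. We write $\delta_x$ for one particle at $x$, and $\eta^{x,y}=\eta-\delta_x+\delta_y$. The symmetric inclusion process has generator $\cL=\sum_n\cL_n$, where
\[
\cL_nf(\eta)=c_n\eta_n(\alpha+\eta_{n+1})[f(\eta^{n,n+1})-f(\eta)]+c_n\eta_{n+1}(\alpha+\eta_n)[f(\eta^{n+1,n})-f(\eta)].
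\]
We shall also use the same process on $\Z$. Let $T_N$ be the first time at which a particle visits $N+1$. The process is killed at $T_\infty=\lim T_N$, when a particle reaches infinity. With $(\alpha)_j=\alpha(\alpha+1)\cdots(\alpha+j-1)$, put
\[
D(z,\eta)=\prod_x\frac{z_x^{\eta_x}}{(\alpha)_{\eta_x}},\qquad \pi(\eta)=\prod_x\frac{(\alpha)_{\eta_x}}{\eta_x!}.
\]

\begin{prop}[\cite{GKR,GKRV}]\label{duality}
Each $\cL_n$ satisfies detailed balance with respect to $\pi$, and
\[
[\cA_nD(\cdot,\eta)](z)=[\cL_nD(z,\cdot)](\eta).
\]
\end{prop}

Both facts follow by direct substitution. The next bound on occupation times will be used repeatedly.

\begin{lemma}\label{green}
Let $g(x,v)=\sum_{n\ge\max(x,v)}(\alpha c_n)^{-1}=C_0\mu^{-\max(x,v)}$. For the inclusion process on $\N$ or $\Z$, and for the unforced energies, we have
\[
\E_\eta\int_0^{T_\infty}\eta_v(t)\,dt\le\sum_x\eta_xg(x,v),\qquad
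\E_y\int_0^\infty y_v(t)\,dt\le\sum_xy_xg(x,v).
\]
For one particle on $\N$ the first bound is an equality.
\end{lemma}

\begin{proof}
For any function $u$ of one site,
\[
\cL_n\sum_x\eta_xu(x)=\alpha c_n(\eta_n-\eta_{n+1})(u(n+1)-u(n)).
\]
Thus $\cL\sum_x\eta_xg(x,v)=-\eta_v$. The same formula holds for $\cA_n$, so the unforced part of \eqref{gen} maps $\sum_xy_xg(x,v)$ to at most $-y_v$. Dynkin's formula gives the bounds. For one particle on $\N$ we have $T_N<\infty$ almost surely, and the boundary term $g(N+1,v)$ tends to zero.
\end{proof}

\subsection{Stationary moments}

\begin{prop}\label{moments}
In the limit \eqref{Sq}, $\E D(z(t),\eta)$ converges to the function $G$ defined by $G(0)=1$ and
\begin{equation}\label{Grec}
G(\eta)=\E_\eta\int_0^{T_\infty}\sum_x\sigma_x\eta_x(t)\,G(\eta(t)-\delta_x)\,dt .
\end{equation}
We have $0<G(\eta)\le C^pp!$ for $|\eta|=p$, and $\cL G\le0$. Each $z_n$ converges in law, together with all its positive moments, and
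\begin{equation}\label{SG}
S_{2p}(n)=(\alpha)_p\,G(p\delta_n),\qquad S_2(n)=c\,\mu^{-n}\quad(n\ge n_0).
\end{equation}
\end{prop}

\begin{proof}
The forcing term of \eqref{gen} maps $D(z,\eta)$ to $\sum_x\sigma_x\eta_xD(z,\eta-\delta_x)$. The two damping terms kill the dual process, at time $T_N$ and at rate $2\kappa\sum k_x^2\eta_x$ respectively. Use Proposition \ref{duality}, Duhamel's formula and induction on $p$. They show that $\E D(z(t),\eta)$ increases with $t$ to the solution of \eqref{Grec} for this killed process. That solution increases to $G$ as $N\uparrow\infty$ and $\kappa\downarrow0$.

The upper bound follows by induction from Lemma \ref{green}. Positivity follows from irreducibility, and $\cL G\le0$ from conditioning on the first jump. The bound $C^pp!$ also holds for the $p$-th moment of $Q_n(\infty)$, by Proposition \ref{dose}. The limiting moments of $Q_n(\infty)$ therefore determine a law, which gives the convergence in law. Finally, the formula for $S_2$ is the equality case of Lemma \ref{green}.
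\end{proof}

\section{Scaling exponents}\label{secscaling}

In this section $p$ is fixed, and constants may depend on it. We write $f\asymp g$ for $cg\le f\le Cg$.

\begin{theorem}\label{scaling}
For every integer $p\ge1$ there is a number $\zeta_{2p}$, independent of the forcing, such that
\[
S_{2p}(n)\asymp k_n^{-\zeta_{2p}},\qquad n\ge0 .
\]
Moreover $\zeta_2=2-\xi$.
\end{theorem}

The exponent is the cost per shell of bringing all $p$ dual particles down to the forced shells. We first show that, on this rare event, the particles stay together. A positive function $u$ with $\cL u\le0$ will be called superharmonic.

\subsection{Localization of the dual particles}

Let $M(\eta)$ be the position of the rightmost particle.

\begin{lemma}\label{harnack}
There is $\vartheta\in(0,1)$ with the following properties. If $\eta$ and $\eta'$ are supported in $[m-r,m]$, then $u(\eta)\ge\vartheta^ru(\eta')$ for every superharmonic $u$. On $\Z$, from any configuration, $M$ decreases by one before $T_\infty$ with probability at least $\vartheta$.
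\end{lemma}

\begin{proof}
The total jump rate is at most $2p(\alpha+p)c_M$. Each possible jump across the edge $M-1$ or $M$ has rate at least $\alpha c_{M-1}$, so its probability is bounded below. At most $p$ such jumps lower $M$ by one.

To go from $\eta$ to $\eta'$, lower $M$ until all particles are at $m-r$. Then raise them one level at a time, leaving behind those that have reached their destination. This takes at most $2pr$ jumps of the above kind. Finally, $u(\eta)$ is at least $u(\eta')$ times the probability of reaching $\eta'$.
\end{proof}

Consider the process on $\Z$ started from $p\delta_0$. Let $\tau_j$ be the first time that $M=-j$, with $\tau_j=\infty$ if this does not happen before $T_\infty$. Put $P_j=\PP(\tau_j<\infty)$, so that $P_{j+1}\ge\vartheta P_j$. Let $\ell(t)$ be the leftmost site visited up to time $t$. On $\{\tau_j<\infty\}$ set $R_j=-j-\ell(\tau_j)\ge0$, and let $d_j$ be the decrease of $\ell$ between $\tau_j$ and $\tau_{j+1}\wedge T_\infty$.

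\begin{lemma}\label{spread}
With $A=4/\vartheta$, we have $\E[A^{R_j+d_j};\,\tau_j<\infty]\le CP_j$ for all $j\ge0$.
\end{lemma}

\begin{proof}
By Lemma \ref{green}, the expected time spent in $\{M\ge-j\}$ is at most $C\mu^j$, from any configuration. Jumps across the edge $-j-i-1$ occur at rate at most $C\mu^{-j-i}$. Hence such a jump occurs while $M\ge-j$ with probability at most $C\mu^{-i}$. The strong Markov property gives, on $\{R_j=r\}$,
\[
\PP(d_j\ge k\mid\mathcal F_{\tau_j})\le C^k\mu^{-kr-k(k-1)/2}.
\]
Consequently
\begin{equation}\label{drift}
\E[A^{R_j+d_j}\mid\mathcal F_{\tau_j}]\le A^{r}(1+C\mu^{-r})\le2A^{r}+C .
\end{equation}
Let $v_j=\E[A^{R_j}\mid\tau_j<\infty]$. Since $R_{j+1}=R_j+d_j-1$ and $P_{j+1}\ge\vartheta P_j$,
\[
v_{j+1}\le\frac{2v_j+C}{A\vartheta}\le\frac{v_j}2+C .
\]
So $v_j$ is bounded, and \eqref{drift} gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{scaling}}

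A translation multiplies all rates by the same constant. Hence the process on $\N$ started from $p\delta_{m+j}$ has the same jump chain as the translated process on $\Z$, until it visits $0$. We keep the notation $\tau_j,R_j,d_j$ for the translated process.

By Lemma \ref{spread} there is $r_0$ such that $\PP(R_j\le r_0\mid\tau_j<\infty)\ge1/2$ for all $j$. Stopping at $\tau_j$ and using Lemma \ref{harnack}, we find that every superharmonic $u$ on $\N$ satisfies
\begin{equation}\label{superlower}
u(p\delta_{m+j})\ge cP_j\,u(p\delta_m),\qquad m>r_0,\ j\ge0 .
\end{equation}

We claim that $Z(n)=G(p\delta_n)$ also satisfies the reverse bound, for $m\ge m_0=\max(r_0,n_0)+1$. Let $T$ be the time of the first visit to $n_0$, or $\infty$ if there is none. The integrand in \eqref{Grec} vanishes before $T$, and $G$ is bounded. Thus
\[
Z(m+j)\le\E[G(\eta(\tau_j));\,\tau_j<T]+C\sum_{i<j}\PP(\tau_i<T\le\tau_{i+1},\ T<\infty).
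\]
The first term is at most $Z(m)\E[\vartheta^{-R_j};\tau_j<\infty]\le CP_jZ(m)$. On the $i$-th event of the sum, $R_i+d_i\ge m+j-i-n_0$. By Lemma \ref{spread} the sum is therefore at most
\[
CA^{-m}\sum_{i<j}P_iA^{-(j-i)}\le CA^{-m}P_j\sum_{i<j}(A\vartheta)^{-(j-i)}\le CP_jZ(m),
\]
where we used $Z(m)\ge\vartheta^mZ(0)$. This proves the claim.

We have shown that $Z(m+j)\asymp P_jZ(m)$ for $m\ge m_0$. It follows that $Z(m_0+j)\asymp P_j$ and $P_{i+j}\asymp P_iP_j$. By Fekete's lemma, applied in both directions, there is a number $\gamma_p$ with
\begin{equation}\label{gamma}
P_j\asymp e^{-\gamma_pj},\qquad G(p\delta_n)\asymp e^{-\gamma_pn}.
\end{equation}
The probabilities $P_j$ do not involve the forcing. In view of \eqref{SG}, the theorem holds with $\zeta_{2p}=\gamma_p/\log\lambda$. \qed

\section{Anomalous scaling}

Dimensional analysis predicts $S_q(n)\asymp k_n^{-q\zeta_2/2}$. This is wrong at every order except the second.

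\begin{theorem}\label{anomaly}
For every real $q>0$ with $q\ne2$ there are $\rho_q,C_q>0$ such that, for all $n$,
\[
S_q(n)\le C_q\,k_n^{-q\zeta_2/2-\rho_q}\quad\text{if }q<2,\qquad
S_q(n)\ge C_q^{-1}k_n^{-q\zeta_2/2+\rho_q}\quad\text{if }q>2 .
\]
In particular $\zeta_{2p}<p\,\zeta_2$ for every $p\ge2$.
\end{theorem}

It is enough to treat $q=1$. For this we construct a supersolution which is homogeneous of degree $1/2$ in the energies. For a nonzero, finitely supported $z\in[0,\infty)^\Z$, let
\[
X=\sum_x\mu^{-x}z_x,\qquad Y=\sum_x\mu^{-2x}z_x,\qquad w_x=\frac{\mu^{-x}z_x}{X},\qquad \varrho=\sum_xw_x^2\in(0,1].
\]

\begin{lemma}\label{super}
There are $\eps,\delta\in(0,1/4]$ such that $\Phi=X^{1/2-\eps}Y^\eps e^{\delta\varrho}$, evaluated along the unforced energies, is a supermartingale for all $N$ and $\kappa$.
\end{lemma}

\begin{proof}
We first work on $\Z$, with $\cA=\sum_n\cA_n$ and $\Gamma(f)=\sum_nc_nz_nz_{n+1}(\nabla_nf)^2$. Then $\cA e^f=e^f(\cA f+\Gamma(f))$. Put
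\[
I=\sum_nc_nw_nw_{n+1},\qquad K=\sum_nc_nw_n^2 .
\]
One checks that $\cA X=0$ and $\cA Y=\nu'X$, where $\nu'=\alpha(\mu^2-1)(\mu-1)/\mu^2$. With $\nu=(\mu-1)^2/\mu$, this gives
\begin{equation}\label{logs}
\cA\log X=-\Gamma(\log X)=-\nu I,\qquad \cA\log Y=\nu'X/Y-\Gamma(\log Y).
\end{equation}
Next write $\varrho=H/X^2$ with $H=\sum_x\mu^{-2x}z_x^2$. From
\[
\cA z_x^2=2(1+\alpha)z_x(c_xz_{x+1}+c_{x-1}z_{x-1})-2\alpha(c_x+c_{x-1})z_x^2
\]
we get $\cA H\le(CI-2\alpha K)X^2$. Since $w_x\le1$, we also have $\Gamma(H)\le CIX^4$. The product rule and the Cauchy--Schwarz inequality then give a constant $C_1$ such that
\begin{equation}\label{corrector}
\cA\varrho\le C_1I-2\alpha K,\qquad\Gamma(\varrho)\le C_1I .
\end{equation}

The three coefficients in $\log\Phi=(\frac12-\eps)\log X+\eps\log Y+\delta\varrho$ have sum at most $3/4$. Therefore
\[
\Gamma(\log\Phi)\le\tfrac34\big[(\tfrac12-\eps)\nu I+\eps\Gamma(\log Y)+\delta C_1I\big].
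\]
Together with \eqref{logs} and \eqref{corrector}, this yields
\begin{equation}\label{APhi}
\frac{\cA\Phi}{\Phi}\le\Big(2\delta C_1-\frac\nu{16}\Big)I+\eps\nu'\frac XY-2\alpha\delta K .
\end{equation}
Let $t=X/Y$, so that $\sum_xw_x/c_x=1/t$. By Markov's inequality, the sites with $c_x\ge t/2$ carry at least half of the weight $w$. Hence
\[
\tfrac14\le K\sum_{x:\,c_x\ge t/2}c_x^{-1}\le CK/t,
\]
that is, $X/Y\le CK$. Choosing first $\delta$ and then $\eps$ small, we obtain $\cA\Phi\le0$ from \eqref{APhi}.

It remains to treat the boundaries. We have
\[
\partial_x\log\Phi=\frac{\mu^{-x}}X\Big[\frac12-\eps+2\delta(w_x-\varrho)\Big]+\eps\frac{\mu^{-2x}}Y .
\]
If $\delta$ was chosen small enough, then $\partial_x\Phi$ is positive and decreasing in $x$. For $z$ supported in $[0,N]$, the unforced part of \eqref{gen} maps $\Phi$ to
\[
\cA\Phi-\alpha c_{-1}z_0(\partial_{-1}-\partial_0)\Phi-\alpha c_Nz_N\partial_{N+1}\Phi-2\kappa\sum_xk_x^2z_x\partial_x\Phi\le0 .
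\]
The unforced solution never vanishes, because the propagator is invertible. So $\Phi$ is a positive local supermartingale, and hence a supermartingale.
\end{proof}

\begin{proof}[Proof of Theorem \ref{anomaly}]
Let $y(t)$ be as in Proposition \ref{dose}, and let $T$ be the first time that $Y\ge\mu^{-n/2}X$. Split $Q_n(\infty)=Q'+Q''$ into the contributions before and after $T$.

Before $T$ we have $\sum_x\sigma_xy_x\le CY\le C\mu^{-n/2}X$. Lemma \ref{green} gives $\E\int_0^\infty X\,dt\le C\mu^{-n}$. Hence $\E Q'\le C\mu^{-3n/2}$.

On $\{T<\infty\}$, Lemma \ref{green} and Jensen's inequality give
\[
\E\big[\sqrt{Q''}\mid\mathcal F_T\big]\le C\sqrt{X(T)}\le C\mu^{\eps n/2}\,\Phi(y(T)).
\]
By Lemma \ref{super}, $\E[\Phi(y(T));T<\infty]\le\Phi(y(0))=e^\delta\mu^{-n(1/2+\eps)}$. Combining the two parts and passing to the limit \eqref{Sq}, we obtain
\[
S_1(n)\le C\mu^{-n(1+\eps)/2}.
\]

Now $f_n(q)=\log\big(\mu^{qn/2}S_q(n)\big)$ is convex in $q$, with $f_n(0)=0$, $f_n(1)\le C-cn$ and $|f_n(2)|\le C$. Hence $f_n(q)\le C-cn\min(q,2-q)$ for $0<q<2$, and $f_n(q)\ge cn(q-2)-Cq$ for $q>2$.
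\end{proof}

\section{Exponents of high order}

From now on constants do not depend on $p$, unless this is indicated.

\begin{theorem}\label{growth}
There is $C$ such that, for all large $p$,
\[
(\log p)^{-C}\le\zeta_{2p}\,\exp\Big(-\sqrt{\tfrac12\log\mu\,\log p}\Big)\le(\log p)^C .
\]
\end{theorem}

The proof follows this picture. No dual particle may escape, so the occupation numbers must fall from $p$ to $1$ on the right of the main cluster. Keeping a ratio $r$ across the edge $n$ costs $c_nr$ per unit time. If the cluster is at $x$ and the cost is $c_x\mu^J$ on each of $J$ edges, the total ratio is about $\mu^{J^2/2}$, which must equal $p$. Moving the cluster by one shell in time $t$ costs $1/(c_xt)$. The best choice of $t$ gives a cost $\mu^{J/2}$ per shell.

\subsection{Lower bound}

For a finitely supported function $f$ of $p$ particles on $\N$, let
\[
\cE_n(f)=\sum_\eta\pi(\eta)c_n\eta_n(\alpha+\eta_{n+1})[f(\eta^{n,n+1})-f(\eta)]^2,\qquad
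\cE(f)=\sum_n\cE_n(f)=\langle f,-\cL f\rangle_\pi .
\]
For a set $A$ of configurations we write $f[A]=\sum_{\eta\in A}\pi(\eta)f(\eta)^2$. The following two inequalities are proved in the Appendix.

\begin{lemma}\label{hardy}
For every such $f$:
\begin{enumerate}
\item[(a)] $\sum_xc_xf[\eta_x\ge1]\le C\cE(f)$.
\item[(b)] If $K,L,H$ are positive integers with $4LK\le H$, then
\[
f[\eta_n\ge H]\le(1+CL^{-\alpha})\,f[\eta_{n+1}\ge K]+C\,\frac{LK}{Hc_n}\,\cE_n(f).
\]
\end{enumerate}
\end{lemma}

\begin{prop}\label{confine}
Let $V(\eta)=p^{-1}\sum_xc_x\eta_x$. If the integer $J\ge1$ satisfies $(8J^2)^J\mu^{J(J+3)/2}\le p$, then
\[
\langle Vf,f\rangle_\pi\le C_2J\mu^{-J}\cE(f),
\]
with a constant $C_2\ge1$ independent of $J$ and $p$.
\end{prop}

\begin{proof}
Take $L=J^2$, so that $L^{-\alpha}\le1/J$. Define $H_J=1$ and $H_j=4L\lceil\mu^{J-j}\rceil H_{j+1}$ for $0\le j<J$. The hypothesis implies $\mu^JH_0\le p$. By Lemma \ref{hardy}(b),
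\[
f[\eta_{x+j}\ge H_j]\le(1+C/J)f[\eta_{x+j+1}\ge H_{j+1}]+C\mu^{-x-J}\cE_{x+j}(f).
\]
Iterating over $j$ gives
\[
\mu^Jc_xf[\eta_x\ge H_0]\le Cc_{x+J}f[\eta_{x+J}\ge1]+C\sum_{j<J}\cE_{x+j}(f).
\]
We sum over $x$ and use Lemma \ref{hardy}(a), which gives $\sum_xc_xf[\eta_x\ge H_0]\le CJ\mu^{-J}\cE(f)$. Since
\[
\eta_x/p\le\mathbf 1_{\{\eta_x\ge H_0\}}+\mu^{-J}\mathbf 1_{\{\eta_x\ge1\}},
\]
one more application of Lemma \ref{hardy}(a) concludes the proof.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{growth}]
Take the largest $J$ allowed in Proposition \ref{confine}. Then $J=\sqrt{2\log p/\log\mu}-O(\log\log p)$. Define $\beta>0$ by $\beta^2=\mu^J/(8C_2J)$, and note that $\beta\le p$.

Let $h_N(\eta)$ be the probability of hitting $p\delta_0$ before $T_N$. Put $\varphi(\eta)=\beta p^{-1}\sum_xx\eta_x$ and $f=e^\varphi h_N$. For two neighbouring configurations, with values $h,h'$ of $h_N$ and $\varphi,\varphi'$ of $\varphi$, we use
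\[
(e^\varphi h-e^{\varphi'}h')^2=(h-h')(e^{2\varphi}h-e^{2\varphi'}h')+hh'(e^\varphi-e^{\varphi'})^2 .
\]
Since $|\varphi-\varphi'|=\beta/p\le1$, the last term is at most $(\beta/p)^2(f^2+f'^2)$. The total jump rate is at most $4p^2V$. Summing over pairs with their conductances, we get
\[
\cE(f)\le\langle e^{2\varphi}h_N,-\cL h_N\rangle_\pi+4\beta^2\langle Vf,f\rangle_\pi\le C_p+\tfrac12\cE(f).
\]
Here we used that $h_N\cL h_N$ vanishes except at $p\delta_0$.

Thus $\cE(f)\le2C_p$, and Lemma \ref{hardy}(a) gives $h_N(p\delta_n)\le C_p'e^{-\beta n}$, uniformly in $N$. The increasing limit of $h_N$ is superharmonic. By \eqref{superlower} and \eqref{gamma} it follows that $\gamma_p\ge\beta$. Finally,
\[
\log\beta=\sqrt{\tfrac12\log\mu\,\log p}-O(\log\log p).\qedhere
\]
\end{proof}

\subsection{Upper bound}

We use duality a second time, to turn $G$ into a supersolution of the diffusion. For finitely supported $z\in[0,\infty)^{\N}$ set
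\[
F(z)=\sum_{|\eta|=p}\pi(\eta)G(\eta)D(z,\eta)=\sum_{|\eta|=p}G(\eta)\prod_i\frac{z_i^{\eta_i}}{\eta_i!}.
\]
By Propositions \ref{duality} and \ref{moments},
\begin{equation}\label{AF}
\sum_{n\ge0}\cA_nF=\sum_{|\eta|=p}\pi(\eta)\,(\cL G)(\eta)\,D(\cdot,\eta)\le0 .
\end{equation}
The function $F$ has positive coefficients and is homogeneous of degree $p$. So, with $u=\log F$, the quantities $u_i=z_i\partial_iu$ are nonnegative and have sum $p$.

Let $J$ be the least positive integer with $\mu^{J(J-1)/2}\ge p$, so that $J=\sqrt{2\log p/\log\mu}+O(1)$. Fix $x>J$ and put
\[
a=x-J,\qquad b=x+J+1,\qquad R=\mu^{x+J}.
\]
For a positive vector $s=(s_a,\dots,s_b)$ let $r_n=\max(s_n/s_{n+1},s_{n+1}/s_n)$. We call $s$ \emph{admissible} if it is nondecreasing on $[a,x]$, nonincreasing on $[x+1,b]$, and
\begin{equation}\label{adm}
R\le c_nr_n\le\mu R\quad(a\le n<b,\ n\ne x),\qquad c_xr_x\le\mu R .
\end{equation}
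The admissible vectors form a convex set in the coordinates $\log s_i$. They are unimodal, and by the choice of $J$ they satisfy
\begin{equation}\label{ends}
s_a\le s_x/p,\qquad s_b\le s_{x+1}/p .
\end{equation}

To each $s$ we associate the random vector with $z_i=s_ie^{\omega_i}$ on $[a,b]$ and $z_i=0$ elsewhere. The $\omega_i$ are independent, with density $\chi(\omega)=\cos^2(\pi\omega/2)$ on $[-1,1]$. We write $|z|=\sum_iz_i$ and
\[
\psi(s)=\E\big[u(z)-p\log|z|\big].
\]

\begin{lemma}\label{gradient}
For admissible $s$ and $a\le i\le b$, we have $\E u_a\le CJ^2$ and $|s_i\,\partial\psi/\partial s_i|\le CJ^3\mu^{J/2}$.
\end{lemma}

\begin{proof}
Let $I=\sum_{n=a}^{b-1}c_nz_nz_{n+1}(\nabla_nu)^2$ and $m_n=\min(z_n,z_{n+1})$. Since $m_n^2\le Cz_nz_{n+1}/r_n$, condition \eqref{adm} gives
\begin{equation}\label{edge}
m_n|\nabla_nu|\le C\sqrt{I/R}\quad(n\ne x),\qquad m_x|\nabla_xu|\le C\mu^{J/2}\sqrt{I/R}.
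\end{equation}
Write $\partial_bu=\partial_{x+1}u-\sum_{n=x+1}^{b-1}\nabla_nu$ and multiply by $z_b$. We have $z_b\le Cm_n$ in this sum, and $z_b\partial_{x+1}u\le pz_b/z_{x+1}\le C$ by \eqref{ends}. The same argument applies at $a$. Hence
\begin{equation}\label{boundary}
u_a+u_b\le C+CJ\sqrt{I/R}.
\end{equation}

Since $z_{a-1}=z_{b+1}=0$ and $F$ is increasing, we have $\cA_{a-1}F\ge-\alpha c_{a-1}u_aF$ and $\cA_bF\ge-\alpha c_bu_bF$. Dividing \eqref{AF} by $F$, we obtain
\begin{equation}\label{cacc}
I+\sum_{n=a}^{b-1}\cA_nu\le\alpha(c_{a-1}u_a+c_bu_b)\le CR+CJ\sqrt{RI}.
\end{equation}
With $v(z)=\prod_{i=a}^bz_i^{\alpha-1}$, one has $\cA_nu=c_nv^{-1}\nabla_n(vz_nz_{n+1}\nabla_nu)$. Let $\phi$ be the density of $z$. It vanishes on the boundary of its support, so integration by parts gives
\[
\E\cA_nu=-c_n\E\big[z_nz_{n+1}\nabla_nu\,\nabla_n\log(\phi/v)\big],\qquad
\partial_i\log(\phi/v)=\frac{(\chi'/\chi)(\omega_i)-\alpha}{z_i}.
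\]
As $\int\chi'^2/\chi<\infty$, the Cauchy--Schwarz inequality gives $|\E\cA_nu|\le C\sqrt{c_nr_n\E I}\le C\sqrt{R\,\E I}$. Taking expectations in \eqref{cacc}, we find $\E I\le CR+CJ\sqrt{R\,\E I}$. The expectation $\E I$ is finite, because $z$ ranges over a compact set on which $F>0$. Therefore
\begin{equation}\label{fisher}
\E I\le CJ^2R .
\end{equation}
Together with \eqref{boundary}, this proves the first claim.

For the second claim, note that $s_i\,\partial\psi/\partial s_i$ is the expectation of
\[
u_i-\frac{pz_i}{|z|}=\sum_j\frac{z_iz_j}{|z|}(\partial_iu-\partial_ju).
\]
By unimodality, $z_iz_j/|z|\le\min(z_i,z_j)\le Cm_n$ for every edge $n$ between $i$ and $j$. The absolute value of the sum is thus at most $CJ\sum_nm_n|\nabla_nu|$. Now use \eqref{edge} and \eqref{fisher}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{growth}]
Define a profile $s^*$ on $[-J-1,J+1]$ as follows. It has $s^*_0=1$, it is nonincreasing away from $0$, and its ratio across the edge $j$ is $\mu^{J-j}$. Let $s^x_i=s^*_{i-x}$. Let $\Psi(x)$ be defined like $\psi$, with the profile $s^x$ restricted to $[x-J,x+J]$. The restrictions of both $s^x$ and $s^{x+1}$ to $[a,b]$ are admissible. We pass from $\Psi(x)$ to $\Psi(x+1)$ in three steps.

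\medskip
\noindent{\bf Adding the site $b$.} This increases $F$. By \eqref{ends}, it increases $p\log|z|$ by at most $C$. Hence $\psi(s^x)\ge\Psi(x)-C$.

\medskip
\noindent{\bf Moving the profile.} Interpolate linearly between $\log s^x$ and $\log s^{x+1}$. There are $2J+2$ coordinates, and each changes by at most $CJ$. Lemma \ref{gradient} gives $\psi(s^{x+1})\ge\psi(s^x)-CJ^5\mu^{J/2}$.

\medskip
\noindent{\bf Removing the site $a$.} Let $z$ be associated with $s^{x+1}$, and let $z'$ be obtained by setting $z_a=0$. For $\eta$ supported in $[a,b]$ with $\eta_a=k$, let $\eta'$ be obtained by moving these $k$ particles to $a+1$. The dual process goes from $\eta'$ to $\eta$ in $k$ jumps, each of probability at least
\[
\frac{\alpha c_a}{2p(\alpha+p)c_b}\ge p^{-C}.
\]
Thus $G(\eta')\ge p^{-Ck}G(\eta)$. The ratio of the monomials of $\eta'$ and $\eta$ in $F(z)$ is
\[
\Big(\frac{z_{a+1}}{z_a}\Big)^k\binom{\eta_{a+1}+k}{k}^{-1}\ge(c/p)^k .
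\]
The map $\eta\mapsto\eta'$ is at most $(p+1)$-to-one. Under the probability on $\eta$ proportional to the terms of $F(z)$, the mean of $\eta_a$ is $u_a$. Jensen's inequality therefore gives
\[
F(z')\ge(p+1)^{-1}p^{-Cu_a}F(z).
\]
Since $|z'|\le|z|$, $\log p\le CJ^2$ and $\E u_a\le CJ^2$, we obtain $\Psi(x+1)\ge\psi(s^{x+1})-CJ^4$.

\medskip
Altogether $\Psi(x+1)\ge\Psi(x)-CJ^5\mu^{J/2}$ for all $x>J$. On the other hand, $p!\,F(z)/|z|^p$ is a multinomial average of $G$. By Lemma \ref{harnack}, $\Psi(x)\le\log G(p\delta_x)+C_p$. Letting $x\to\infty$ and using \eqref{gamma}, we conclude that
\[
\gamma_p\le CJ^5\mu^{J/2}\le C(\log p)^{5/2}\exp\sqrt{\tfrac12\log\mu\,\log p}\,.\qedhere
\]
\end{proof}

\subsection{Large fluctuations}

Theorem \ref{growth} shows that there is no smallest positive local scaling exponent. Amplitudes $k_n^{-h}$ occur with probability at least a power of $k_n$, however small $h>0$ is.

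\begin{coro}
Let $|\theta_n|$ have the limit law of Proposition \ref{moments}. Put $L=\log(1/h)$ and $\Delta=\exp\sqrt{\frac12L\log\mu}$. There is $C$ such that, for every small $h>0$ and all $n\ge n(h)$,
\[
k_n^{-\Delta L^C}\le\PP\big(|\theta_n|\ge k_n^{-h}\big)\le k_n^{-\Delta L^{-C}} .
\]
\end{coro}

\begin{proof}
For the upper bound take $p=\lceil1/h\rceil$. Markov's inequality bounds the probability by $C_pk_n^{4-\zeta_{2p}}$, and Theorem \ref{growth} applies.

For the lower bound take $p=\lceil\Delta^2/h\rceil$. Then $\sqrt{\log p}=\sqrt L+O(1)$, so $\zeta_{2p}\le\Delta L^C<2ph$ for small $h$. Hence $S_{2p}(n)/2\ge k_n^{-2ph}$ for large $n$. By the Paley--Zygmund inequality the probability is at least $S_{2p}(n)^2/(4S_{4p}(n))$. Since $S_{4p}(n)$ is bounded in $n$, this is at least $c_pk_n^{-2\zeta_{2p}}$.
\end{proof}

\section{Appendix: Proof of Lemma \ref{hardy}}

{\bf Part (a).} Let $\omega$ be a configuration of $p-1$ particles, and put $\varphi_\omega(x)=f(\omega+\delta_x)$. We have
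\[
\pi(\omega+\delta_x)=\pi(\omega)\frac{\alpha+\omega_x}{1+\omega_x}\le\pi(\omega).
\]
Hence $f[\eta_x\ge1]\le\sum_\omega\pi(\omega)\varphi_\omega(x)^2$, while
\[
\cE_n(f)=\sum_\omega\pi(\omega)c_n(\alpha+\omega_n)(\alpha+\omega_{n+1})[\varphi_\omega(n+1)-\varphi_\omega(n)]^2 .
\]
It is therefore enough to show that $\sum_xc_x\varphi(x)^2\le C\sum_nc_n[\varphi(n+1)-\varphi(n)]^2$ for finitely supported $\varphi$. This follows from Minkowski's inequality and the identity
\[
\sqrt{c_x}\,\varphi(x)=\sum_{i\ge0}\mu^{-i/2}\sqrt{c_{x+i}}\,[\varphi(x+i)-\varphi(x+i+1)].
\]

\medskip
\noindent{\bf Part (b).} It suffices to bound $f[\eta_n\ge H,\ \eta_{n+1}<K]$. Fix the sum $\eta_n+\eta_{n+1}=m\ge H$ and all the other occupation numbers, and regard $f$ as a function of $k=\eta_{n+1}$.

Recall that $(\alpha)_k/k!\asymp(k+1)^{\alpha-1}$. In the range $k\le2LK\le m/2$, up to a common factor, the weight of $k$ is thus comparable to $(k+1)^{\alpha-1}$. The conductance between $k$ and $k+1$ is comparable to $c_nm(k+1)^\alpha$. Put
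\[
\mathcal D=\sum_{j<2LK}(j+1)^\alpha[f(j+1)-f(j)]^2 .
\]
For $k<K$ and $LK\le l<2LK$, the Cauchy--Schwarz inequality gives
\[
f(k)^2\le2f(l)^2+2\mathcal D\sum_{j=k}^{2LK-1}(j+1)^{-\alpha}.
\]
Average over $l$ with weights proportional to $(l+1)^{\alpha-1}$. Then multiply by $(k+1)^{\alpha-1}$ and sum over $k<K$. Since $\sum_{k\le j}(k+1)^{\alpha-1}\le C(j+1)^\alpha$, we get
\[
\sum_{k<K}(k+1)^{\alpha-1}f(k)^2\le CL^{-\alpha}\sum_{l=LK}^{2LK-1}(l+1)^{\alpha-1}f(l)^2+CLK\,\mathcal D .
\]
Restoring the common factor and summing over the fixed variables, we obtain
\[
f[\eta_n\ge H,\ \eta_{n+1}<K]\le CL^{-\alpha}f[\eta_{n+1}\ge K]+C\frac{LK}{Hc_n}\cE_n(f).
\]
This proves (b). \qed

\end{document}
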